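\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newenvironment{proof}{\medskip\noindent{\it Proof}:\ }{\hfill$\square$\medskip}
\newenvironment{remark}{\begin{trivlist}
\item[\hskip \labelsep {\bfseries Remark}]}{\end{trivlist}}

\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Vol{Vol}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\tr{tr}
\def\d{{\rm d}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Sph{\mathbb{S}}
\def\G{\mathcal{G}}
\def\X{\mathcal{X}}
\def\D{\mathcal{D}}
\def\m{\mathfrak{m}}
\def\cls{\mathfrak{a}}
\def\eps{\epsilon}
\def\heps{\hat\epsilon}
\def\te{\tilde e}

\begin{document}

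\title{Minimal Lagrangians in negative K\"ahler--Einstein manifolds: existence, homology and equidistribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact K\"ahler--Einstein manifold with negative scalar curvature and complex dimension $n\geq 3$. We prove that $M$ contains infinitely many closed, smoothly immersed, minimal Lagrangian submanifolds.

A class in $H_n(M;\Q)$ has a positive multiple represented by such a submanifold if and only if it is annihilated by the odd Chern classes of $M$. The representatives can be chosen so that their tangent planes equidistribute in the Lagrangian Grassmannian bundle.

We first build closed Lagrangians which are almost minimal, by duality and cut-and-paste. We then join many copies of these by Lawlor necks, placed so that the errors cancel.
\end{abstract}

\section{Introduction}

Let $(M,J,\omega)$ be a compact K\"ahler manifold of complex dimension $n$. An immersed $n$-dimensional submanifold is \textit{minimal Lagrangian} if its mean curvature and the restriction of $\omega$ both vanish. Bryant \cite{Bryant} showed that these equations, although overdetermined in general, have many local solutions when $M$ is K\"ahler--Einstein (KE).

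Closed solutions are much harder to find. If the scalar curvature is negative then each of them is strictly stable, hence isolated. Lotay and Pacini \cite{LP} describe them as the critical points of a convex functional on the space of totally real submanifolds, and as the zeros of a moment map. They list their existence among the main open problems of the subject, and ask whether it is governed by a stability condition.

The examples in the literature depend on special features of $M$. They arise as real loci \cite{Bryant}, in locally symmetric spaces and products of curves \cite{Schoen, Lee1}, as vanishing cycles near a degeneration \cite{Ruan, BR}, or by deforming the metric in one of these situations \cite{Lee2, LPpersist}. Minimizing area among Lagrangian surfaces \cite{SW} is a general method when $n=2$, but the minimizers may have cone points and need not be minimal. In this paper we show that, when $n\geq 3$, no special feature is needed.

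\paragraph{Existence.} Our main result is Theorem \ref{thm:main}. Let $M$ be any compact negative KE manifold with $n\geq 3$. By a minimal Lagrangian we will mean a smooth immersion of a closed oriented manifold, possibly disconnected. We prove the following.
\begin{itemize}
\item $M$ contains infinitely many distinct connected minimal Lagrangians.\vspace{-4pt}
\item A class $\cls\in H_n(M;\Q)$ has a positive multiple represented by a minimal Lagrangian if and only if $c_{2j+1}(M)\cap\cls=0$ for all $j\geq 0$. In particular, this applies to the class of any closed oriented totally real submanifold.\vspace{-4pt}
\item For each such $\cls$, including $\cls=0$, there is a sequence of these representatives whose tangent planes equidistribute in the bundle of Lagrangian planes.
\end{itemize}
Thus, at the level of rational homology, the only obstruction to existence is topological. The last statement may be compared with the problem of Lowe, Marques and Neves \cite{LMN} on the limiting distribution of large minimal Lagrangians in a product of two curves.

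\paragraph{Approximate solutions.} Minimal Lagrangians lift to Legendrians of phase zero in the unit canonical bundle. In Section \ref{s:small} we construct closed Legendrians of arbitrarily small phase. The Hahn--Banach theorem, used in the spirit of Sullivan \cite{Sullivan}, first gives cycles with a positive and a negative part. We then cancel the negative part against pieces of the positive one. The outcome is a smooth Legendrian relative of the polyhedral cycles with prescribed Gauss image in \cite{BI, DLY}. We borrow Po\'enaru's folding trick, cf.~\cite{Gromov}, and the use of the function ${\rm Re}\,z^{3/2}$ to resolve branching, cf.~\cite{He}.

\paragraph{Necks.} A Legendrian of phase $O(e)$ and curvature $O(1/\delta)$ can be perturbed to an exact solution if $e\ll\delta^2$. Our approximate solutions are far from satisfying this. In Sections \ref{s:linear} and \ref{s:gluing} we improve them by inserting Lawlor necks \cite{Lawlor}, each of which transfers a little phase from one sheet to another. Correcting an error $e$ requires necks of size proportional to $e^{1/n}$. When $n\geq 3$ the error therefore decreases faster than $\delta^2$, and finitely many rounds suffice.

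Gluing a fixed number of Lawlor necks is well understood \cite{Butscher, Joyce}. Treating a large number of necks as point sources goes back to the doubling constructions of Kapouleas \cite{Kap}, and matching pieces by means of equidistribution is an idea of Kahn and Markovic \cite{KM}.

\paragraph{Open problems.} Our method gives no control on the topology of the submanifolds or on the multiple of $\cls$, and it does not give embeddings. The question in \cite{LP} of existence in a \textit{fixed} homotopy class of totally real immersions is thus not answered here, nor is that of uniqueness. The gluing uses both $n\geq 3$ and the sign of the curvature.

\section{The unit canonical bundle}\label{s:setup}

From now on $M$ is compact and connected, $n\geq 3$, and the metric is KE with Einstein constant $-1$.

\subsection{Legendrians and their phase}

Let $\pi:Y\to M$ be the circle bundle of $(n,0)$-forms which have modulus one on unitary frames, and let $\Omega$ be the tautological $n$-form on $Y$. The Levi-Civita connection defines a $1$-form $\alpha$ on $Y$ such that
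\begin{equation}\label{eq:structure}
\d\alpha=\pi^*\omega,\qquad \d\Omega=-i\alpha\wedge\Omega.
\end{equation}
Thus $\alpha$ is a contact form, and its Reeb field $R$ generates the circle action. The bundle $\xi=\ker\alpha\simeq\pi^*TM$ inherits a Hermitian structure and a connection. For functions on $Y$, the symbol $\nabla$ denotes differentiation along $\xi$ only.

Let $\G\to Y$ be the bundle of oriented Lagrangian planes in $\xi$. The \textit{phase} $\theta:\G\to\R/2\pi\Z$ is defined by $\Omega|_P=e^{i\theta(P)}\vol_P$. A \textit{Legendrian} is a compact oriented $n$-manifold $L$, possibly disconnected, immersed in $Y$ tangentially to $\xi$. It is closed unless we say otherwise. Its metric, second fundamental form $A$ and class $[L]\in H_n(M;\Z)$ are those of its Lagrangian projection to $M$.

By \eqref{eq:structure} and Cartan's formula, this projection has mean curvature $J\nabla\theta$. It is therefore minimal if $\theta\equiv 0$, in which case we call $L$ \textit{special}. Normal Legendrian variations have the form $hR+J\nabla h$, and the same computation gives
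\begin{equation}\label{eq:variation}
\dot\theta=\Delta h-h,\qquad \dot{\vol}=-\langle\nabla\theta,\nabla h\rangle\vol.
\end{equation}
A function $H$ on $Y$ generates the contact vector field $HR+J\nabla H$. By \eqref{eq:variation}, the induced flow on $\G$ changes $\theta$ at the rate
\begin{equation}\label{eq:D}
\D H(P):=\tr_P\nabla^2H-H.
\end{equation}
Along a Legendrian we have $\D H=\Delta H-H-\langle J\nabla\theta,\nabla H\rangle$.

\subsection{Perturbing to a special Legendrian}

\textit{Notation.} We write $\lesssim$ for inequality up to a constant. Let $r\leq 1$ be a positive function on $L$ with $|\nabla^ir|\lesssim r^{1-i}$. We write $f=O_r(F)$ if $|\nabla^if|\lesssim Fr^{-i}$ for $i=0,1,\dots$. Estimates on derivatives are only needed up to a large finite order, which is allowed to drop in the course of an argument.

\medskip

Assume $A=O_r(1/r)$. Moser's argument, applied to the normal exponential map in $M$, gives a Weinstein neighbourhood of width comparable to $r$, with scale-invariant bounds. It lifts to $Y$. A function $h$ with $|\nabla h|/r+|\nabla^2h|$ small thus defines a Legendrian $L_h$, its \textit{graph}, and by \eqref{eq:variation}
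\begin{equation}\label{eq:graph}
\theta(L_h)=\theta(L)+\Delta h-h+Q(\nabla h/r,\nabla^2h).
\end{equation}
Here $Q$ is smooth, vanishes to second order at the origin and satisfies scale-invariant bounds.

The next lemma is our final step. Notice that it does not involve the volume or the diameter of $L$.

\begin{lem}\label{l:shadow}
Let $\delta\leq 1$ be a constant and assume $A=O_\delta(1/\delta)$, $\theta=O_\delta(e)$. If $e/\delta^2$ is small enough, depending on the implicit constants, then there is a special Legendrian $L_h$ with $h=O_\delta(e)$.
\end{lem}

\begin{proof}
Let $\|\cdot\|$ be the $C^{2,1/2}$ norm at scale $\delta$. For $s\in[0,1]$ we solve $\theta(L_h)=(1-s)\theta(L)$ subject to $\|h\|\leq c\delta^2$, with $c$ small. The linearization is elliptic with zeroth order coefficient $-1$, so it is invertible. At a maximum of $h$ we have $\nabla h=0$ and $\nabla^2h\leq 0$, so $\Delta h+Q\leq 0$ and $h\leq s\theta$. Minima are similar, so $|h|\lesssim e$. The Schauder estimate $\|h\|\lesssim e+\|h\|^2/\delta^2$ then gives $\|h\|\lesssim e$. The set of $s$ for which there is a solution is thus open and closed. Higher estimates follow from elliptic regularity.
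\end{proof}

\subsection{Families of Legendrians}\label{ss:families}

Let $\mu_L$ be the push-forward to $\G$ of the volume of $L$. Let $\d y$ be the normalized contact volume on $Y$. Set $\mu_0=\int\mu_{0,y}\,\d y$, where $\mu_{0,y}$ is the ${\rm SU}(n)$-invariant probability measure on the planes of phase zero at $y$.

Fix functions $H_1,\dots,H_D$ whose $2$-jets span at each point of $Y$, with $H_D=1$. For $g\in\R^D$ let $\phi_g$ be the composition of their contact flows for times $g_1,\dots,g_D$, the Reeb flow being applied last. For each $P\in\G$, the map $g\mapsto\phi_g(P)$ is a submersion near $0$. Fix a smooth probability density $\chi$ supported in the unit ball and let $\chi_\zeta(g)=\zeta^{-D}\chi(g/\zeta)$. For a measure $\mu$ on $\G$ and small $\zeta$, set
$$\mu^\zeta:=\int(\phi_g)_*(j_g\mu)\,\chi_\zeta(g)\,\d g,$$
where $j_g(P)=1+O(|g|)$ is the Jacobian of $\phi_g$ on $P$. Thus $\mu_L^\zeta$ is the average of the measures $\mu_{\phi_g(L)}$. The operator $\mu\mapsto\mu^\zeta$ has a smooth kernel, so it turns weak convergence into uniform convergence of densities.

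\begin{definition}
A measure on $\G$ is $\kappa$-uniform if it has the form $\int\mu_y\,\d y$, with $\mu_y$ supported on the fibre over $y$, and $|\int F\,\d\mu_y-\int F\,\d\mu_{0,y}|\leq\kappa$ for all $y$ and all $1$-Lipschitz $F:\G\to[-1,1]$.
\end{definition}

\begin{lem}\label{l:uniform}
Let $\kappa,a\leq 1$.
\begin{itemize}
\item[(i)] If $\mu$ is $\kappa$-uniform then $\mu^\zeta$ is $(\kappa+C\zeta)$-uniform.\vspace{-4pt}
\item[(ii)] Assume $\mu^\zeta$ is $\kappa$-uniform. Then $\mu$ has mass $\lesssim\zeta^{2n+1}$ over any ball of radius $\zeta$ in $Y$. Suppose $\mu'$ is obtained by multiplying $\mu$ by a function with values in $[1-a,1+a]$, then transporting mass by at most $a$ in $\G$ and at most $a\zeta$ in $Y$. Then $(\mu')^\zeta$ is $(\kappa+Ca+C\zeta)$-uniform.
\end{itemize}
\end{lem}

\begin{proof}
Let $K_y(y')$ be the density at $y$ of the distribution of $\phi_g(y')$. It is supported within distance $C\zeta$ of $y$, it is $\lesssim\zeta^{-2n-1}$, its Lipschitz constant is $\lesssim\zeta^{-2n-2}$, and $\int K_y\,\d y'=1+O(\zeta)$. For $F$ as in the definition,
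$$\int F\,\d\mu^\zeta_y=\int(F+O(\zeta))K_y\,\d\mu.$$
This gives (i). The mass bound in (ii) holds because $\phi_g$ moves points by $O(\zeta)$. It implies that the right-hand side changes by $O(a+\zeta)$ when $\mu$ is replaced by $\mu'$.
\end{proof}

We will often need to pass from a continuous family to finitely many copies of $L$, with points matched in pairs. Here $L$ may have boundary. Set $\X=\R^D\times L$, and think of $x=(g,p)$ as the point $p$ of $\phi_g(L)$. It has a position $y(x)\in Y$ and a tangent plane $P(x)\in\G$. Give $\X$ the measure $\m=\chi_\zeta(g)\,\d g\otimes\vol_{\phi_g(L)}$, so that $P_*\m=\mu_L^\zeta$.

\begin{lem}\label{l:select}
Let $\Pi$ be a measure on $\X\times\X$ with marginals $\rho^+\m$ and $\rho^-\m$. Let $s>0$ be a locally constant function on $L$. Assume that, for each $g$, the integral of $\rho^++\rho^-$ over any ball of radius $2s$ in $L$ is at most $1/4$. Partition $L$ into finitely many measurable cells. Then for each $\tau>0$ there are $g_1,\dots,g_m$ in the support of $\chi_\zeta$, and finitely many points labelled $+$ or $-$ on each copy $\phi_{g_i}(L)$, such that:
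\begin{itemize}
\item the points on any one copy are $s$-separated;\vspace{-4pt}
\item the $+$ points are matched bijectively with the $-$ points, and each pair lies within $\tau$ of the support of $\Pi$;\vspace{-4pt}
\item the number of $\pm$ points in a cell $V$ of the $i$-th copy is within $2$ of an average of $\int_V\rho^\pm(g,\cdot)$ over values of $g$ with $|g-g_i|<\tau$;\vspace{-4pt}
\item as $\tau\to 0$ the counting measures of the $g_i$ and of the pairs, divided by $m$, converge weakly to $\chi_\zeta\,\d g$ and to $\Pi$.
\end{itemize}
\end{lem}

\begin{proof}
We use Haxell's theorem \cite{Haxell}. If the vertices of a graph of maximal degree $d$ are split into groups of size at most $k$, with $k\geq 3d$, then there is a proper $k$-colouring in which no colour occurs twice in a group.

Divide the support of $\chi_\zeta$, and each cell, into pieces of diameter much smaller than $\tau$ and $s$. Collapse each piece to one of its points, so that $\chi_\zeta\,\d g$ and $\Pi$ become atomic. Perturb the non-zero masses slightly to rational numbers and multiply by a common denominator $m$. Each chosen value $g_a$ now has an integer multiplicity $m_a$, and we have a finite list of pairs, with repetitions.

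For fixed $a$, consider all members of these pairs which lie over $g_a$, and join two of them if their distance is less than $s$. This graph has degree at most $m_a/3$. In each cell split the points of each sign into groups of size $m_a$ and one smaller group. Apply Haxell's theorem with $m_a$ colours, and place each colour class on its own copy of $\phi_{g_a}(L)$.
\end{proof}

\section{Legendrians with small phase}\label{s:small}

In this section we construct the approximate solutions. Set $U_\eps=\{|\theta|<\eps\}\subset\G$. We fix a closed oriented $n$-manifold $N$, possibly empty, and a map
\begin{equation}\label{eq:formal}
f:N\to M\quad\text{with}\quad f^*TM\simeq TN\otimes\C.
\end{equation}

\subsection{Folded cycles}

\begin{definition}
A folded cycle in $U_\eps$ is a pair $(L^+,L^-)$ of Legendrians with boundary, with tangent planes in $U_\eps$, together with an identification of collars of their boundaries under which the immersions and orientations agree. Its class is that of the cycle $L^+-L^-$ in $M$.
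\end{definition}

For example, a disc and a small compactly supported perturbation of it form a folded cycle of class zero. We are looking for folded cycles with $L^-$ empty.

\begin{lem}\label{l:fold}
For each $\eps>0$ there is a folded cycle in $U_\eps$ of class $f_*[N]$.
\end{lem}

\begin{proof}
Make the isomorphism in \eqref{eq:formal} unitary. Each $T_pN$ becomes an oriented Lagrangian plane, which has phase zero at exactly one point of $Y$ over $f(p)$. This is a formal Legendrian immersion with planes in $U_\eps$. The corresponding differential relation is locally integrable, microflexible and invariant under orientation-preserving diffeomorphisms. On open manifolds it thus satisfies Gromov's parametric $h$-principle \cite{Gromov}, \cite[Chapter 13]{EM}: genuine solutions are weakly homotopy equivalent to formal ones.

We may assume $N$ is connected. Cover it by the complement of a closed disc and by an open disc, overlapping in $\Sph^{n-1}\times(0,3)$. We obtain solutions $f_0$, $f_1$ on these two sets, and a path $f_s$ of solutions joining them on the overlap, which together represent $f$ up to homotopy. If $s'$ is close to $s$ then, near $\Sph^{n-1}\times[1,2]$, the immersion $f_{s'}$ is a small graph over $f_s$. Cutting off its potential gives a solution which equals $f_s$ near level $2$ and $f_{s'}$ near level $1$.

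Choose a fine subdivision $0=s_0<\dots<s_k=1$. Let $L^-$ consist of the $k$ annuli which interpolate in this way between $f_{s_{i-1}}$ and $f_{s_i}$. Let $L^+$ consist of $f_0$ up to level $2$, the annuli $f_{s_i}(\Sph^{n-1}\times[1,2])$ for $0<i<k$, and $f_1$ from level $1$ onwards.
\end{proof}

\subsection{Making the negative part small}

\begin{lem}\label{l:null}
Let $F\in C^\infty(\G)$. If $\int F\,\d\mu_{L^+}=\int F\,\d\mu_{L^-}$ for all folded cycles of class zero in $U_\eps$, then $\int F\,\d\mu_0=0$.
\end{lem}

\begin{proof}
Lift $F$ to the bundle of unitary frames $(e_i)$ of $\xi$. Let $E_i$ be the horizontal lift of $e_i$. Let $RF$ and $F^i$ be the derivatives of $F$ along the horizontal lifts of $R$ and $Je_i$. Let $\partial^{ij}$ be the vertical fields given by purely imaginary symmetric matrices, and set $F^{ij}=\partial^{ij}F$.

On a Legendrian disc in $U_\eps$ the first variation of $\int F$ vanishes. The variation $hR+J\nabla h$ rotates tangent planes by $\nabla_i\nabla_jh$, so by \eqref{eq:variation}
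$$RF-\nabla_iF^i+\nabla_i\nabla_jF^{ij}+\Div(F\nabla\theta)=0.$$
Along the disc $\nabla_i=E_i+A_{ikl}\partial^{kl}$ and $\nabla_i\theta=A_{ikk}$. At a point where $A=0$ we thus find
$$RF-E_iF^i+E_iE_jF^{ij}+T^{ijkl}\nabla_iA_{jkl}=0,\qquad T^{ijkl}:=\partial^{kl}\partial^{ij}F+F\delta^{ij}\delta^{kl}.$$
The tensor $A$ is totally symmetric, and $T$ is symmetric within each pair of indices and under exchange of the pairs. Hence the last term involves only the totally symmetric part of $\nabla A$. Given $P\in U_\eps$, we can choose the third and fourth derivatives of a potential so as to obtain a disc tangent to $P$ for which, at that point, $A=0$ and this symmetric part is arbitrary. We conclude that, over $U_\eps$,
$$RF=E_iF^i-E_iE_jF^{ij},\qquad \partial^{11}\partial^{11}F+F=0.$$

Let $\bar F(s)$ be the average of $F$ over the frames of phase $s$. The fields $E_i$, $R$, $\partial^{11}$ preserve the natural volume of the frame bundle, and they change $\theta$ at the rates $0$, $-1$, $1$. The two identities thus give $\bar F'=0$ and $\bar F''+\bar F=0$ on $(-\eps,\eps)$. Hence $\bar F(0)=0$.
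\end{proof}

\begin{lem}\label{l:cancel}
For each $\eps>0$, the pair $(\mu_0,0)$ is a weak limit of pairs $(t\mu_{L^+},t\mu_{L^-})$, where $t>0$ and $(L^+,L^-)$ is a folded cycle of class zero in $U_\eps$.
\end{lem}

\begin{proof}
Let $\mathcal{C}_\eps$ be the set of pairs of measures which, for every $\eps'>\eps$, are such limits for cycles in $U_{\eps'}$. It is a closed convex cone. We claim that there is $c=c(n)>0$ such that, for non-negative measures $\mu^\pm$ and $\nu$,
\begin{equation}\label{eq:cancel}
(\mu^++\nu,\ \mu^-+\nu)\in\mathcal{C}_\eps\ \Longrightarrow\ (\mu^++(1-c)\nu,\ \mu^-+(1-c)\nu)\in\mathcal{C}_\eps.
\end{equation}
By iteration it then follows that $(\mu^+,\mu^-)\in\mathcal{C}_\eps$.

Fix a small $\zeta$. Choose a cycle for which the densities $t\mu^\zeta_{L^\pm}$ are uniformly close to $(\mu^\pm+\nu)^\zeta$. This remains true if we leave out thin collars. The minimum $\nu'$ of these two densities and $\nu^\zeta$ is then close to $\nu^\zeta$. Take $L=L^+\sqcup L^-$ and let $v$ be the volume of a Euclidean ball of small radius $s$. Let $\Pi$ be the measure on pairs $(x,x')$, from the families of $L^+$ and $L^-$ respectively, for which $P(x)=P(x')$ is distributed according to $c\nu'/(tv)$, and $x,x'$ then follow the conditional distributions of $\m$ away from the collars. We have $\rho^\pm\leq c/v$, so for small $c$ Lemma \ref{l:select} applies with separation $20s$.

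Let $s\to0$, with $\tau\ll s^2$. Near a matched pair one sheet is a graph over the other, with potential $o(s^2)$ in $C^2$ at scale $s$. By cutting off this potential we make the two sheets coincide on a ball of radius $2s$, moving tangent planes by $o(1)$. We then remove the ball of radius $s$ from both. This gives a folded cycle of class zero whose measures, multiplied by $t/m$, tend to $t\mu^\zeta_{L^\pm}-c\nu'$. Since $\zeta$ was arbitrarily small, \eqref{eq:cancel} follows.

Now consider the span, in $C^0(\G)$, of the densities $(\mu_{L^+}-\mu_{L^-})^\zeta$ for cycles of class zero in $U_\eps$. If a measure annihilates this span then its image under the adjoint of $\mu\mapsto\mu^\zeta$ is a smooth function satisfying the hypothesis of Lemma \ref{l:null}. By the Hahn--Banach theorem, $\mu_0^\zeta$ lies in the closure of the span. Rational combinations are realized, up to a factor $t$, by disjoint unions and by exchanging $L^+$ and $L^-$. So there is a single cycle with $t(\mu_{L^+}-\mu_{L^-})^\zeta$ uniformly close to $\mu_0^\zeta$. The pair $(t\mu_{L^+}^\zeta,t\mu_{L^-}^\zeta)$ lies in $\mathcal{C}_{\eps+C\zeta}$, and we may subtract from it the minimum of its two densities. Thus $(\mu_0^\zeta,0)\in\mathcal{C}_{\eps+C\zeta}$. Finally let $\eps$ and $\zeta$ tend to zero.
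\end{proof}

\subsection{Removing the negative part}

\begin{prop}\label{p:approx}
For each small $\eps>0$ there are a closed Legendrian $L$ with $|\theta|\leq\eps$ and a number $t>0$ such that $[L]$ is a positive multiple of $f_*[N]$ and $t\mu_L^\eps$ is $C\eps$-uniform.
\end{prop}

\begin{proof}
Let $\zeta$ be a small fixed multiple of $\eps$. Add many copies of a cycle from Lemma \ref{l:cancel} to one from Lemma \ref{l:fold}. We obtain a folded cycle in $U_\zeta$ of class $f_*[N]$ for which $t\mu_{L^+}^\zeta$ and $t\mu_{L^-}^\zeta$ are uniformly as close as we like to $\mu_0^\zeta$ and $0$. Extend $L^-$ slightly beyond its boundary, to a Legendrian $\hat L$. We proceed in two steps.

\paragraph{Covering {\boldmath $L^-$} by discs of {\boldmath $L^+$}.} Any plane with $|\theta|\lesssim\zeta$ is the centre of a ball of radius $O(\zeta)$ in its fibre whose $\mu^\zeta_{0,y}$-mass is bounded below in terms of $\zeta$. We can therefore find a measure $\Pi$ on pairs $(x,x')$, from the families of $L^+$ and $L^-$, with $y(x)=y(x')$ and with planes at distance $O(\zeta)$, whose marginals are as follows. On $L^-$ the density is $C_0s^{-n}$, where $s$ is small and $C_0=C_0(n)$ is large. On $L^+$ the density is at most an arbitrarily small multiple of $s^{-n}$, and it vanishes near the boundary.

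Apply Lemma \ref{l:select}, with separation $20s$ on $L^+$ and a small multiple of $s$ on $L^-$. Use cells in $L^-$ of diameter less than $s/2$ and volume at least $4s^n/C_0$, so that each contains a selected point. We write $L^\pm$ and $\hat L$ again for the unions of the copies. Then $L^-$ is covered by the balls $B(p_i,s)\subset\hat L$ around its selected points. Cutting off potentials as before, we arrange that $L^+$ contains disjoint discs $D_i$, away from its boundary, which coincide with the balls $B(p_i,3s)$. The phase is still $O(\zeta)$.

\paragraph{Absorbing one ball.} We show how to remove $B(p_i,s)$ from $L^-$, using $D_i$ and leaving the other discs intact. Choose a radius in $(2s,5s/2)$ for which the sphere around $p_i$ is transverse to $\partial L^-$, and let $B'$ be the closed ball it bounds. Shrink the common collar $\partial L^-\times[0,1]$ until it is very thin, and consider the hypersurface
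$$\Sigma=(\partial L^-\cap B')\times\{1/2\}.$$
A neighbourhood of $\Sigma$ in $\hat L$ occurs twice in $L^+$: in the collar and in $D_i$. Cut both sheets along $\Sigma$ and reglue them crosswise. Near $\partial\Sigma$ the result is a branched double cover of $\hat L$.

The normal bundle of $\partial\Sigma$ is trivialized by $\Sigma$, so there is a complex normal coordinate $z$, and $\sqrt z$ is a coordinate on the cover. Replace the cover by the graph of $a\,{\rm Re}\,z^{3/2}$, cut off outside a small neighbourhood of $\partial\Sigma$. This graph is smoothly immersed. Where $|z|\geq Ka^2$, the Hessian of the potential is $O(K^{-1/2})+o(1)$ as $a\to0$. Where $|z|\leq Ka^2$, the graph converges after rescaling to the product of $\R^{n-2}$ with the graph of the differential of the harmonic function ${\rm Re}\,z^{3/2}$, which has the same phase as $\R^n$. For small $a$ the phase is thus as close as we like to that of $\hat L$.

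A neighbourhood of $\partial L^-\cup(L^-\cap\bar B(p_i,s))$ in $L^-$ now embeds in the new $L^+$: points of $\partial L^-\times[0,1/2)$ go to the collar, and the others go to $D_i$. Remove a smaller neighbourhood, with smooth boundary, from both $L^+$ and $L^-$. We obtain a folded cycle of the same class whose negative part is covered by the remaining balls.

\medskip

After finitely many such steps $L^-$ is empty. Then $L=L^+$ is closed and has phase $O(\zeta)$, so $|\theta|\leq\eps$. The total volume involved in the modifications is at most a constant times that of the negative part. Hence a multiple of $\mu_L$ is weakly as close as we like to $\mu_0^\zeta$. By Lemma \ref{l:uniform}(i) the measure $(\mu_0^\zeta)^\eps$ is $C\eps$-uniform, and the result follows.
\end{proof}

\section{Redistributing the phase}\label{s:linear}

Proposition \ref{p:approx} gives no bound on curvature, so Lemma \ref{l:shadow} does not apply to it. We now set up a procedure which reduces the phase at a controlled cost, and solve the linear problem on which it rests.

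\subsection{Networks}\label{ss:networks}

Let $\eps$ be small. Set $\heps=\eps^{1/4n}$ and $\eta=\eps^\gamma$. Given a length $S\leq\eps$, define
$$\sigma_2=\eta^{2n+5}S,\qquad \sigma_1=\eta^3\sigma_2,\qquad \sigma=\eta^2\sigma_1,\qquad \sigma_*=\sigma(\sigma/S)^{4/(2n-5)}.$$
Necks will be counted in cells of size $\sigma_2$. Their typical spacing will be $\sigma_1$, and their minimal spacing will be comparable to $\sigma$. The ratios of these lengths are powers of $\eta$. We write $\eta^{-C}$ for any power whose exponent depends only on $n$. Only finitely many occur, and we fix $\gamma=\gamma(n)>0$ so small that $\heps\eta^{-C}\leq 1$ for all of them. For $e\leq\eps$ we set
$$\te=e/\eta,\qquad e'=\eta^4e,\qquad \delta=\te^{1/n}\sigma_1.$$
Thus $e^{1/n}\sigma\leq\delta\leq\heps\sigma_*$.

\begin{definition}\label{def:network}
An $(e,\kappa)$-network consists of a Legendrian $L$, a function $r:L\to(0,\sigma]$ with $r=O_r(r)$, and a closed Riemannian manifold $B$ with a finite set of points, called ends, such that the following hold.
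\begin{itemize}
\item[(N1)] $B$ has bounded geometry at scale $S$. The ends are $8\sigma$-separated, and each ball of radius $\sigma_2$ contains $\lesssim(\sigma_2/\sigma_1)^n$ of them.\vspace{-4pt}
\item[(N2)] The set $\{r\geq\sigma_*\}$ is identified with $B$ minus small discs around the ends. On this set the two metrics differ by $O_r(\heps)$ and $A=O_r(\heps/r)$. The function $r$ is comparable to the distance to the nearest end where this is at most $2\sigma$, and equals $\sigma$ elsewhere.\vspace{-4pt}
\item[(N3)] Each component of $\{r\leq\sigma_*\}$ joins two ends, and has diameter $\lesssim\sigma_*$ and volume $\lesssim\sigma_*^n$. On all of $L$ we have $r\gtrsim\delta$ and $A=O_r(1/r)$. On $\{r\leq\sigma/2\}$ we have $-\Delta r^{5/2-n}\gtrsim r^{1/2-n}$.\vspace{-4pt}
\item[(N4)] $\theta=O_r(e)$.\vspace{-4pt}
\item[(N5)] Let $L^\circ\subset L$ be the set of points of $B$ at distance at least $10\sigma$ from the ends. For some $t>0$, the measure $t\mu_{L^\circ}^e$ is $\kappa$-uniform.
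\end{itemize}
\end{definition}

Divide $B$ into the Voronoi \textit{cells} of a maximal $\sigma_2$-separated set. They have diameter $\lesssim\sigma_2$, volume comparable to $\sigma_2^n$ and boundary area $\lesssim\sigma_2^{n-1}$. By (N1), the set $L^\circ$ fills all but a fraction $O(\eta^{2n})$ of each cell.

\begin{prop}\label{p:step}
Fix $K\geq 1$ and a number of derivatives. There is $\kappa_0>0$ such that the following holds for small $\eps$. Let $L$ be an $(e,\kappa)$-network with
$$\kappa\leq\kappa_0,\qquad \eps^K\leq e\leq\eps,\qquad \delta^2\leq\eta^2e.$$
Then there is an $(\eta e,\kappa+\eta)$-network $L'$, with the same $\eps$ and $S$, whose class is a positive multiple of $[L]$. It satisfies the stronger bounds $\theta=O_r(e')$ and $r\gtrsim\delta$.
\end{prop}

The implicit constants for $L'$, and the threshold for $\eps$, depend on the implicit constants for $L$. They do not depend on $S$, on $e$ or on the volume of $L$. The constant $\kappa_0$ does not depend on the implicit constants. The proof takes up the rest of this section and the next.

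\subsection{Lawlor necks}\label{ss:lawlor}

A transverse pair of Lagrangian planes $(P,P')$ in $\C^n$ is unitarily equivalent to the pair $\R^n$, ${\rm diag}(e^{i\varphi_j})\R^n$, for some angles $\varphi_j\in(0,\pi)$. We only need angles close to $\pi/n$. If $\sum\varphi_j=\pi$ then there is a special Lagrangian $\Sph^{n-1}\times\R\subset\C^n\setminus\{0\}$ asymptotic to the two planes, depending smoothly on the angles and on a scale \cite{Lawlor}. The explicit formulae, cf.~\cite{IJO}, show that its ends are the graphs over $P$ and $P'$ of the differentials of functions
\begin{equation}\label{eq:lawlor}
v_\pm(X)=\mp\frac{q}{(n-2)\Vol(\Sph^{n-1})}\,|X|^{2-n}+O(|X|^{-n}),
\end{equation}
with the same constant $q>0$. We choose the scale so that $q=\delta^n$. The neck lifts to a Legendrian in $\C^n\times\R$, for the contact form $\d z+\frac12{\rm Im}(\bar w\cdot\d w)$. Its ends are asymptotic to $P\times\{0\}$ and $P'\times\{\ell\}$, where $\ell$ is $\delta^2$ times a smooth function of the angles. If the sum of the angles is only close to $\pi$, we define the neck and $\ell(P,P')$ by first rescaling the angles to have sum $\pi$.

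Fix a smooth, ${\rm U}(n)$-invariant function $k(P,P')\geq 0$ of pairs of unoriented Lagrangian planes in the same tangent space of $M$. We take it supported where all angles are close to $\pi/n$, and positive where they equal $\pi/n$. By homogeneity we can normalize it so that
$$\int k(P,\cdot)\,\d\mu_{0,y}=\int k(\cdot,P)\,\d\mu_{0,y}=1$$
for each $P$ of phase zero at $y$. Notice that, if $(P,P')$ lies in the support of $k$ and both planes have phase $O(e)$ at $y$, then $\sum\varphi_j=\pi+O(e)$.

\subsection{The density of necks}

Let $L$ be as in Proposition \ref{p:step}. We use the notation of Section \ref{ss:families}, with $\zeta=e$ and $\X=\R^D\times L^\circ$. A neck will lower $\int\theta$ by $q$ on its first sheet and raise it by $q$ on its second. Necks cannot change the average phase of all the sheets through a point of $Y$, so this average has to be corrected by a contact Hamiltonian.

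\begin{lem}\label{l:linear}
There are a function $H$ on $Y$ and a measure $\Pi$ on $\X\times\X$ with the following properties.
\begin{itemize}
\item The $j$-th derivatives of $H$, $\nabla H$ and $\nabla^2H$, in all directions, are $\lesssim\te e^{-j}$.\vspace{-4pt}
\item On the support of $\Pi$, the pair $(P(x),P(x'))$ lies in the support of $k$, and $y(x')$ is obtained from $y(x)$ by the Reeb flow for time $\ell(P(x),P(x'))$.\vspace{-4pt}
\item The marginals $\rho^\pm\m$ of $\Pi$ satisfy $\rho^\pm\lesssim\te$ and $\rho^+-\rho^-=\theta+\D H+O(e')$.
\end{itemize}
\end{lem}

\begin{proof}
Write $t\m=\int\m_y\,\d y$, with $\m_y$ supported on $\{y(x)=y\}$. By (N5), $P_*\m_y$ is within $\kappa$ of $\mu_{0,y}$. Say that a function on $\X$ or $\X\times\X$ has \textit{size} $a$ if, for $|g|\leq 2e$, its $j$-th derivatives in the variables $g$ are $\lesssim ae^{-j}$. For example, $\theta$ has size $e$. If $F$ has size $a$ then
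\begin{equation}\label{eq:fibre}
\Big|\partial_y^j\int F\,\d\m_y\Big|\lesssim ae^{-j}.
\end{equation}
Indeed, for fixed $p$ the map $g\mapsto y(g,p)$ is a submersion. It pushes $F\chi_e\,\d g$ forward to a function supported in a ball of radius $Ce$, with $j$-th derivatives $\lesssim ae^{-2n-1-j}$. We then integrate over $p$, using the mass bound in Lemma \ref{l:uniform}(ii).

\paragraph{Exchange at a point.} Let $\bar k(x,x')=k(P(x),P(x'))+k(P(x'),P(x))$ and
$$\mathcal{L}u(x)=\int\bar k(x,x')\big(u(x)-u(x')\big)\,\d\m_{y(x)}(x').$$
We claim that, if $F$ has size $a$ and $\int F\,\d\m_y=0$ for all $y$, then $\mathcal{L}u=F$ has a solution of size $a$ with $\sup|u|\leq C(n)\sup|F|$.

Write $\mathcal{L}=c\,(1-\mathcal{K})$, where $c(x)=\int\bar k\,\d\m_y$ is close to $2$. Then $\mathcal{K}$ is a Markov operator with invariant measure $c\,\m_y$. Consider first the same operator for $\mu_{0,y}$. The kernel of its square is positive near the diagonal and ${\rm SU}(n)/{\rm SO}(n)$ is connected, so some fixed power has a kernel bounded below. This lower bound persists when $\kappa$ and $\eps$ are small. That power of $\mathcal{K}$ thus contracts oscillations by a definite factor, and $u=\sum_{i\geq0}\mathcal{K}^i(F/c)$ converges with the stated bound. For the derivatives, notice that $\mathcal{K}u$ is the pull-back of a function on $\G$. On each fibre it solves a uniformly invertible equation whose operator and right-hand side depend on $y$ as in \eqref{eq:fibre}. Differentiating this equation shows that $u=F/c+\mathcal{K}u$ has size $a$.

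\paragraph{The average over all sheets.} We claim that, for any $F$ of size $a$, there is a function $H$ with $\int(F+\D H)\,\d\m_y=0$ for all $y$, and such that the $j$-th derivatives of $H$, $\nabla H$, $\nabla^2H$ are $\lesssim a\eta^{-1/2}e^{-j}$.

By \eqref{eq:D}, the map $H\mapsto\int\D H\,\d\m_y$ is a second order operator in the directions of $\xi$. The orthogonal projections onto the planes of phase zero have average $\frac12{\rm Id}$. The coefficients are therefore within $C\kappa$ of those of $\frac12\Delta_b-1$, where $\Delta_b=\tr_\xi\nabla^2$, and by \eqref{eq:fibre} their $j$-th derivatives are $\lesssim e^{-j}$. Let $S^{i,p}$ be the space of functions with $i$ derivatives along $\xi$ in $L^p$. For $1<p<\infty$ the operator $\frac12\Delta_b-1$ is an isomorphism $S^{i+2,p}\to S^{i,p}$ \cite{FS, RS}. If $\kappa_0$ is small we can thus solve for $H$ by a Neumann series. Since $R$ commutes with $\nabla$, differentiating the equation gives, inductively,
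$$\|R^jH\|_{S^{i+2,p}}\lesssim ae^{-i-j}.$$
The Sobolev inequality on balls of radius $e$ turns these into pointwise bounds, at the cost of a factor $e^{-(2n+1)/p}$. This is at most $\eta^{-1/2}$ for $p=2(2n+1)K/\gamma$.

\paragraph{The height of the necks.} Write $\m_y=\chi_e\lambda_y$, where $\lambda_y$ is defined like $\m_y$ but without the weight $\chi_e$. Let $x+\ell$ denote the result of adding $\ell$ to the last coordinate of $g$. Given a function $\Phi$ on $\X\times\X$, push $\int\lambda_y\otimes\lambda_y\,\d y$ forward by $(x,x')\mapsto(x,x'+\ell)$ and multiply it by $t^{-1}k\,\Phi\,\chi_e(x)\chi_e(x')$. The Reeb flow preserves volumes, $k$ and $\ell$, so the resulting measure has marginal densities
\begin{align*}
\rho^+(x)&=\int k\,\Phi(x,x'+\ell)\,\chi_e(x'+\ell)\,\d\lambda_{y(x)}(x'),\\
\rho^-(x')&=\int k\,\Phi(x-\ell,x')\,\chi_e(x-\ell)\,\d\lambda_{y(x')}(x).
\end{align*}
Set $T_\ell\Phi=\rho^+-\rho^-$, and define $T_0$ in the same way with $\ell=0$. If $[u]$ denotes $u(x)-u(x')$ then $T_0[u]=\mathcal{L}u$. Since $|\ell|\lesssim\delta^2\leq\eta^2e$, the argument for \eqref{eq:fibre} shows that $T_\ell-T_0$ sends functions of size $a$ to functions of size $\eta^2a$.

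We start from the constant $\te$. The function $T_0\te$ has size $\te$, integrates to zero against each $\m_y$, and is bounded by $(C\kappa+O(e))\te$. Hence there is $u_0$ of size $\te$ with $T_0(\te+[u_0])=0$ and $|u_0|\leq\te/8$. The remainder $F_1=\theta-T_\ell(\te+[u_0])$ has size $e$. For $i=1,2,3$ use the two claims to solve $\mathcal{L}u_i=F_i+\D H_i$, and set $F_{i+1}=(T_0-T_\ell)[u_i]$. Each round gains a factor $\eta^{3/2}$, so $F_4=O(e')$. With
$$H=H_1+H_2+H_3,\qquad \Phi=\te+[u_0+u_1+u_2+u_3]$$
we obtain $T_\ell\Phi=\theta+\D H-F_4$. Finally, $|u_i|\lesssim e\eta^{-1/2}\ll\te$ for $i\geq 1$, so $0<\Phi\leq2\te$. The corresponding measure is the required $\Pi$.
\end{proof}

\subsection{A contactomorphism}

The flow of $H$ may move points further than the scale on which $\D H$ varies. We therefore apply it one scale at a time.

\begin{lem}\label{l:contact}
There are a function $H'$, with $|\nabla^i(H-H')|\lesssim\te\sigma^{2-i}$ for $i\leq 2$, and a contactomorphism $\psi$ isotopic to the identity, with the following properties.
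\begin{itemize}
\item $\psi$ moves points of $\G$ by $O(\heps)$ and has Jacobian $1+O(\heps)$.\vspace{-4pt}
\item On any Legendrian with $A=O_r(1/r)$ and $r\leq\sigma$ we have $\D H'=O_r(\te)$. The map $\psi$ changes its metric by $O_r(\heps)$, its second fundamental form by $O_r(\heps/r)$ and its phase by $\D H'+O_r(e')$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\lambda_0=\max(\sigma,e)$. For $\lambda=2^j\lambda_0$, mollify $H$ at scale $\lambda$ using a partition of unity and convolution on the Heisenberg group in Darboux charts. With a kernel which reproduces affine functions of the horizontal variables, Taylor's formula gives
$$|\nabla^i(H-H^\lambda)|\lesssim\te\lambda^{2-i}\quad(i\leq2),\qquad |\nabla^iH^\lambda|\lesssim\te\lambda^{2-i}\quad(i\geq2).$$
These bounds allow us to take $H^\lambda=0$ for $\lambda\geq1$, and $H^{\lambda_0}=H$ if $\lambda_0=e$. Set $H'=H^{\lambda_0}$. Let $\psi$ be the composition of the time-one flows of the functions $H^\lambda-H^{2\lambda}$, the smallest $\lambda$ being applied first. There are $O(|\log e|)$ factors.

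Rescale a Darboux chart by $\lambda$ horizontally and by $\lambda^2$ vertically. In this chart the factor of scale $\lambda$ is $O(\te)$-close to the identity, with all derivatives, and the earlier factors together move points and planes by $O(\te|\log e|)$. This factor thus changes the phase by $\D(H^\lambda-H^{2\lambda})$, evaluated on the original plane, up to $O_r(\te^2|\log e|)$. We now sum over $\lambda$, using $\te|\log e|\leq\heps$ and $\te^2|\log e|^2\leq e'$.
\end{proof}

\section{Gluing}\label{s:gluing}

We now complete the proof of Proposition \ref{p:step}. Errors and potentials will be measured against the weights
$$W=(\sigma/r)^{n-1/2},\qquad \widehat W=S^2+r^2W.$$
We chose $\sigma_*$ so that $r^2W=S^2$ at $r=\sigma_*$. We will use the following consequences of the definitions:
\begin{equation}\label{eq:weights}
\te\lesssim e'W\ \text{ for } r\leq 2\sigma_*,\qquad e'W\lesssim e^{1/2n}\leq\heps^2\ \text{ for } r\gtrsim\delta,\qquad \widehat W\leq\eta^{-C}r^2W.
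\end{equation}

\subsection{Inserting the necks}

Apply Lemma \ref{l:select} to $\Pi/q$, with separation $20\sigma$ and the cells of Section \ref{ss:networks}. This is possible because the marginal densities are $\lesssim\te/q=\sigma_1^{-n}$. The tolerance $\tau$ is chosen last, and we ignore errors which tend to zero with it. Since $|g_i|\leq e$, each copy $\phi_{g_i}(L)$ satisfies (N2)--(N4). Let $B'$ be the corresponding union of copies of $B$, with the selected points added to the ends. Then (N1) holds.

Near a matched pair, lift Darboux coordinates on $M$, unitary at the origin, to coordinates $(w,z)$ on $Y$ in which $\alpha$ has the form of Section \ref{ss:lawlor}. The two sheets are graphs over the asymptotic planes of the Legendrian neck. By (N2) and (N4) their potentials satisfy
$$u_\pm=O_r(\heps r^3/\sigma+er^2),\qquad \delta\leq r=|X|\leq 2\sigma.$$
Let $\vartheta$ be a cut-off function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Replace the two discs by the neck, changing the potentials $v_\pm$ of its ends to
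$$\vartheta(|X|/\sigma)\,v_\pm+\big(1-\vartheta(|X|/C\delta)\big)\,u_\pm.$$
The orientations match because all phases are small. Doing this for every pair, we obtain a closed Legendrian $L^\#$ of class $m[L]$.

On each new neck define $r=|w|$ for $|w|\leq\sigma/2$, and interpolate to the value $\sigma$. On a minimal $n$-dimensional submanifold of $\C^n$ we have
$$-\Delta|w|^{-a}\geq a(n-2-a)|w|^{-a-2}\qquad(a>0).$$
We take $a=n-5/2$. The glued neck differs from the exact one by a relative error $O_r(\heps)$, so (N2) and (N3) hold on $L^\#$.

In our coordinates the phase of a graph is the sum of the arctangents of the eigenvalues of the Hessian, plus a constant $O(e)$, plus a smooth term which vanishes at the origin. The neck solves the flat equation and $\nabla^2v_\pm=O_r((\delta/r)^n)$. For $r\geq C\delta$ the phase of $L^\#$ is thus
\begin{equation}\label{eq:neckphase}
\theta+b_\pm+O_r\big((\delta/r)^n(\heps r/\sigma+e)\big),
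\end{equation}
where $\theta$ is the phase of the original sheet. Here $b_\pm$ is the Laplacian of $\vartheta(|X|/\sigma)$ times the leading term in \eqref{eq:lawlor}. It is supported in $\sigma/2\leq|X|\leq\sigma$, it is $O_r(q/\sigma^n)$, and its Euclidean integral is $\mp q$. For $r\lesssim\delta$ the whole phase is bounded by the error term in \eqref{eq:neckphase}. Since $(\delta/r)^n\leq\eta^{-C}e'W(\sigma/r)^{1/2}$, this error term is
$$\lesssim\eta^{-C}(\heps+e^{1-1/2n})\,e'W\lesssim e'W.$$

Now let $\Lambda=\psi(L^\#)$. By Lemma \ref{l:contact} it still satisfies (N2) and (N3). Let $\beta$ be a cut-off function equal to $0$ for $r\leq\sigma_*$ and to $1$ for $r\geq2\sigma_*$. On $B'$ define
$$F=\beta\,(\theta+\D H')+\sum b_\pm,$$
where $\theta$ and $\D H'$ are computed on the copies before gluing, and the sum is over the new ends. Then $F=O_r(\te\eta^{-2n})$. By \eqref{eq:neckphase}, Lemma \ref{l:contact} and the first inequality in \eqref{eq:weights},
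\begin{equation}\label{eq:thetaLambda}
\theta(\Lambda)=F+O_r(e'W).
\end{equation}

\subsection{Cancellation}

The function $F$ is larger than the original phase, but its averages are small.

\begin{lem}\label{l:weak}
The solution of $(\Delta_{B'}-S^{-2})v=F$ satisfies $v=O_r(e'S^2)$ on $\{r\geq\sigma_*\}$.
\end{lem}

\begin{proof}
Write $F=\sum F_V$, where $F_V$ consists of the restriction of $\beta(\theta+\D H')$ to the cell $V$ and of the terms $b_\pm$ for the $N^\pm$ points selected in $V$. Then
$$\int F_V=\Big(\int_{V\cap L^\circ}(\theta+\D H)-q(N^+-N^-)\Big)+\int_{V\cap L^\circ}\D(H'-H)+O\big(\te(\eta^{2n}+\heps)\sigma_2^n\big).$$
By Lemmas \ref{l:select} and \ref{l:linear} the first term is $O(e'\sigma_2^n+q)$. For the second we use the formula after \eqref{eq:D} and the divergence theorem. The boundary of $V\cap L^\circ$ has area $\lesssim\sigma_2^{n-1}+\eta^{2n}\sigma_2^n/\sigma$, and $|\nabla(H'-H)|\lesssim\te\sigma$. The second term is thus $\lesssim\te(\sigma/\sigma_2+\eta^{2n}+\sigma^2+e)\sigma_2^n$. Since $\sigma/\sigma_2=\eta^5$ and $q=\te\eta^{3n}\sigma_2^n$, we conclude that $|\int F_V|\lesssim e'\sigma_2^n$.

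Let $G>0$ be the Green function of $S^{-2}-\Delta_{B'}$ with a given pole, and let $d$ be the distance to the pole. We have $\int G=S^2$. Bounded geometry gives $G\lesssim d^{2-n}$ for $d\leq S$, and $|\nabla G|\lesssim G/\min(d,S)$ everywhere. Notice that $\int G/\min(d,S)\lesssim S$. The cells within distance $C\sigma_2$ of the pole contribute $\lesssim\sigma_2^2\sup|F|$ to $\int GF$. On each other cell we compare $G$ with a constant. This gives
$$|v|\lesssim e'S^2+\sigma_2S\sup|F|\lesssim e'S^2.$$
Since $\sigma^2\te\eta^{-2n}\leq e'S^2$, the derivative bounds follow from interior estimates.
\end{proof}

\subsection{The nonlinear problem}

We cannot yet solve $\theta(\Lambda_h)=0$, since $h$ could be large enough to destroy the necks. Instead we solve
\begin{equation}\label{eq:massive}
\theta(\Lambda_h)=\beta h/S^2.
\end{equation}
By \eqref{eq:graph} this reads $\mathcal{P}h=-\theta(\Lambda)-Q$, where $\mathcal{P}=\Delta-1-\beta S^{-2}$.

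For large $C$ we have $-\mathcal{P}(CS^2+r^2W)\gtrsim W$. On $\{r\leq\sigma/2\}$ this is (N3), and elsewhere it holds because $\beta=1$ and $|\Delta(r^2W)|\lesssim1$. By the maximum principle and Schauder estimates at scale $r$, the inverse of $\mathcal{P}$ is uniformly bounded from the $C^{0,1/2}$ space with weight $W$ to the $C^{2,1/2}$ space with weight $\widehat W$.

Next we check that
$$\mathcal{P}(\beta v)=F+O_r(e'W).$$
For $\sigma_*\leq r\leq2\sigma_*$ both $\mathcal{P}(\beta v)$ and $F$ are $O_r(e'W)$, by Lemma \ref{l:weak} and the choice of $\sigma_*$. For $r\geq2\sigma_*$ their difference is $(\Delta-\Delta_{B'}-1)v$. By (N2) this is $\lesssim e'S^2(\heps/r^2+1)\lesssim e'$.

Write $h=-\beta v+h_1$. In view of \eqref{eq:thetaLambda}, the equation becomes $\mathcal{P}h_1=O_r(e'W)-Q$. If $h=O_r(e'\widehat W)$ then, by \eqref{eq:weights},
\begin{equation}\label{eq:relative}
|\nabla h|/r+|\nabla^2h|\lesssim\eta^{-C}e'W\lesssim\eta^{-C}\heps^2.
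\end{equation}
On such functions $Q$ has Lipschitz constant $\lesssim\eta^{-C}\heps^2\leq\heps$ between our two spaces. The contraction principle gives a solution of \eqref{eq:massive}, and elliptic regularity shows that it is smooth with $h=O_r(e'\widehat W)$.

Set $L'=\Lambda_h$. By \eqref{eq:relative} it satisfies (N2) and (N3), with $r\gtrsim\delta$. On the support of $\beta$ we have $\widehat W\leq2S^2$, so \eqref{eq:massive} gives $\theta(L')=O_r(e')$.

\subsection{Uniformity}

It remains to check (N5), with weight $t/m$ and at the scale $\eta e$. Consider the copies of $L^\circ$, with the balls of radius $10\sigma$ around the new ends removed. They are not affected by the gluing. By the last property in Lemma \ref{l:select}, any weak limit of their weighted measures as $\tau\to0$ is $t\mu^e_{L^\circ}$ multiplied by a function $1-O(\eta^{2n})$.

By Lemma \ref{l:contact}, the measure $\psi_*(t\mu^e_{L^\circ})$ is $(\kappa+C\heps)$-uniform. On the region in question, passing to the graph of $h$ changes planes and volumes by $O(\heps)$. It moves points of $Y$ by $O(e'S^2/\sigma)$, which is at most $\eta^2\cdot\eta e$ because $S\leq\eps$. We now apply both parts of Lemma \ref{l:uniform}, with $\zeta=\eta e$ and $a=O(\eta^2)$. For small $\tau$ this gives (N5) with constant $\kappa+\eta$. Proposition \ref{p:step} is proved.

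\section{Existence of minimal Lagrangians}\label{s:existence}

\subsection{The iteration}

\begin{prop}\label{p:exact}
Let $f:N\to M$ be as in \eqref{eq:formal}. Then $\mu_0$ is a weak limit of measures $t\mu_L$, where $L$ is a special Legendrian and $[L]$ is a positive multiple of $f_*[N]$.
\end{prop}

\begin{proof}
Let $K=12/\gamma+18$. Fix enough derivatives for $K/\gamma$ successive applications of Proposition \ref{p:step}, and a constant $\kappa_0$ which works for all of them. Call a Legendrian $(\eps,s,\kappa)$-\textit{good} if $s\leq\eps$, $|\theta|\leq\eps$, $|A|\leq1/s$ and some multiple of $\mu_L^\eps$ is $\kappa$-uniform. For any small $\eps_0$, Proposition \ref{p:approx} provides an $(\eps_0,s_0,C\eps_0)$-good Legendrian, with no control on $s_0>0$.

\paragraph{Smoothing.} Given a good Legendrian, set $S=\eps s$ and run mean curvature flow on its projection for time $S^2$. The flow preserves the Lagrangian condition \cite{Smoczyk} and lifts to the Legendrian flow with velocity $\theta R+J\nabla\theta$. By \eqref{eq:variation}, $\dot\theta=\Delta\theta-\theta$. The standard short-time estimates give $|\nabla^iA|\lesssim s^{-1}T^{-i/2}$ at times $T\leq S^2$. At the final time we thus have $A=O_S(\eps/S)$ and $\theta=O_S(\eps)$, with constants depending only on $M$. Points move by $O(\eps S)$, and planes and volumes change by $O(\eps)$. By Lemma \ref{l:uniform}(ii) the result is an $(\eps,\kappa+C\eps)$-network, with $B=L$, no ends and $r=\sigma$.

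\paragraph{First stage.} Smooth, then apply Proposition \ref{p:step} once, with $e=\eps$. The new Legendrian has $|\theta|\leq\eta\eps$ and $|A|\lesssim1/\delta\ll1/(\eps^2s)$. The complement of $L^\circ$ accounts for a fraction $O(\eta^{2n})$ of the volume near each cell, and cells are much smaller than $\eta\eps$. Including it therefore changes the uniformity constant by $O(\eta^{2n})$. We obtain an $(\eps^{1+\gamma},\eps^2s,\kappa+3\eps^\gamma)$-good Legendrian.

The smoothing resets all implicit constants, so we can repeat this indefinitely. We find good Legendrians with
$$\eps_{j+1}=\eps_j^{1+\gamma},\qquad s_j=s_0\prod_{i<j}\eps_i^2=s_0(\eps_j/\eps_0)^{2/\gamma},\qquad \kappa_j\lesssim\eps_0^\gamma.$$
For large $j$ we have $s_j\geq\eps_j^{2/\gamma+1}$. The curvature is now bounded by a fixed power of $1/\eps_j$.

\paragraph{Second stage.} Fix such a $j$, set $\eps=\eps_j$ and smooth once more. Then $\sigma_1\geq\eps^{2/\gamma+3}$. Keeping $\eps$ and $S$ fixed, apply Proposition \ref{p:step} with $e=\eps,\ \eta\eps,\ \eta^2\eps,\dots$ for as long as $\delta^2\leq\eta^2e$. Notice that
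$$\delta^2/e=\eta^{-2/n}\sigma_1^2\,e^{-(1-2/n)}.$$
Since $n\geq3$, the condition $\delta^2\leq\eta^2e$ implies $e\geq\sigma_1^6\geq\eps^K$. The hypotheses of the proposition thus hold at each step, and there are at most $K/\gamma$ steps. In particular all implicit constants stay bounded, independently of $\eps$.

Each step multiplies $\delta^2/e$ by less than $\eta^{-1}$. At the last one we therefore have $\delta^2>\eta^3e$. Its output satisfies $A=O_\delta(1/\delta)$ and $\theta=O_\delta(e')$, with $e'/\delta^2<\eta$. Lemma \ref{l:shadow} now gives a special Legendrian $L$.

Every step multiplies the homology class by a positive integer. By (N1), (N3) and (N5), a multiple of $\mu_L$ is within $O(\eps_0^\gamma)$ of $\mu_0$ when tested on bounded $1$-Lipschitz functions. Since $\eps_0$ is arbitrarily small, the result follows.
\end{proof}

\subsection{Homology classes}

The classes $f_*[N]$ can be identified by standard methods.

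\begin{lem}\label{l:chern}
Assume $\cls\in H_n(M;\Q)$ satisfies $c_{2j+1}(M)\cap\cls=0$ for all $j\geq0$. Then a positive multiple of $\cls$ has the form $f_*[N]$, with $f$ as in \eqref{eq:formal}.
\end{lem}

\begin{proof}
Regard complexification $B{\rm SO}\to B{\rm U}$ as a fibration, and let $E\to M$ be its pull-back under the map classifying $TM$. The cohomology of the fibre ${\rm U}/{\rm SO}$, with real coefficients, is an exterior algebra on classes $x_{4j+1}$ which transgress to the $c_{2j+1}$. Compact K\"ahler manifolds are formal \cite{DGMS}, so $H^*(E;\R)$ is computed by the complex
$$H^*(M;\R)\otimes\Lambda(x_1,x_5,\dots),\qquad \d x_{4j+1}=c_{2j+1}(M).$$
The differential lowers the number of exterior factors by one. Hence the kernel of $H^*(M;\R)\to H^*(E;\R)$ is the ideal generated by the odd Chern classes. The class $\cls$ vanishes on this ideal, so it lifts to $H_n(E;\Q)$.

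By the Pontryagin--Thom construction and Serre's theorem, a positive multiple of the lift is represented by a map $N\to E$ for which $TN$ is stably isomorphic to the pull-back of the universal bundle. The projection $f:N\to M$ thus satisfies \eqref{eq:formal} stably. Complex bundles of rank $n$ on an $n$-manifold are in the stable range, so \eqref{eq:formal} holds.
\end{proof}

Let ${\rm Lag}(M)$ be the bundle of oriented Lagrangian planes in $TM$. It has a natural probability measure, built from the volume of $M$ and the ${\rm U}(n)$-invariant measure on the fibres. Projection identifies $\{\theta=0\}\subset\G$ with ${\rm Lag}(M)$, and $\mu_0$ with this measure. We can now state our main result.

\begin{thm}\label{thm:main}
Let $M$ be a compact connected K\"ahler--Einstein manifold with negative scalar curvature and complex dimension $n\geq3$. For $\cls\in H_n(M;\Q)$ the following are equivalent.
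\begin{itemize}
\item[(a)] $c_{2j+1}(M)\cap\cls=0$ for all $j\geq0$.\vspace{-4pt}
\item[(b)] A positive multiple of $\cls$ is represented by a totally real immersion of a closed oriented $n$-manifold.\vspace{-4pt}
\item[(c)] There are smooth minimal Lagrangian immersions of non-empty, closed, oriented, possibly disconnected manifolds $L_i$, each representing a positive multiple of $\cls$, such that
$$\lim_{i\to\infty}\frac{1}{\Vol(L_i)}\int_{L_i}F(T_pL_i)\,\vol=\int_{{\rm Lag}(M)}F\,\d\mu_0$$
for every continuous function $F$ on ${\rm Lag}(M)$.
\end{itemize}
\end{thm}

\begin{proof}
Lagrangians are totally real, so (c) implies (b). Along a totally real immersion $TM$ is the complexification of a real bundle, so its odd Chern classes are torsion. Thus (b) implies (a). Finally, (a) implies (c) by Lemma \ref{l:chern} and Proposition \ref{p:exact}.
\end{proof}

Condition (a) always holds for $\cls=0$, and $\mu_0$ has full support. Passing to components, we deduce the following.

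\begin{cor}
Every $M$ as in Theorem \ref{thm:main} contains infinitely many closed connected immersed minimal Lagrangians with distinct images. Their tangent planes are dense in ${\rm Lag}(M)$, and their classes span the subspace of $H_n(M;\Q)$ defined by (a).
\end{cor}

\begin{remark}
If $n\leq5$, or if $M$ is a ball quotient, then (a) reduces to the obvious condition $[\omega]\cap\cls=0$. In general it is stronger. Let $M$ be the product of smooth hypersurfaces of degrees $6$ and $7$ in $\C\mathbb{P}^4$, and let $x$, $y$ be the first Chern classes of the factors. The Poincar\'e dual of $x^3-x^2y+xy^2-y^3$ is annihilated by $c_1(M)=x+y$. It pairs non-trivially with ${\rm ch}_3(M)=\frac{211}{6}x^3+\frac{169}{24}y^3$, hence with $c_3(M)$.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{BR} O.~Biquard and Y.~Rollin, \emph{Smoothing singular constant scalar curvature K\"ahler surfaces and minimal Lagrangians}, Adv. Math. \textbf{285} (2015); arXiv:1211.6957.

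\bibitem{Bryant} R.~L. Bryant, \emph{Minimal Lagrangian submanifolds of K\"ahler--Einstein manifolds}, Lecture Notes in Math. \textbf{1255}, Springer, 1987.

\bibitem{BI} D.~Burago and S.~Ivanov, \emph{Gaussian images of surfaces and ellipticity of surface area functionals}, Geom. Funct. Anal. \textbf{14} (2004).

\bibitem{Butscher} A.~Butscher, \emph{Regularizing a singular special Lagrangian variety}, Comm. Anal. Geom. \textbf{12} (2004).

\bibitem{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. \textbf{29} (1975).

\bibitem{DLY} A.~De Rosa, Y.~Lei and R.~Young, \emph{Construction of fillings with prescribed Gaussian image and applications}, arXiv:2401.10858.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem{FS} G.~B. Folland and E.~M. Stein, \emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. \textbf{27} (1974).

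\bibitem{Gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Haxell} P.~E. Haxell, \emph{On the strong chromatic number}, Combin. Probab. Comput. \textbf{13} (2004).

\bibitem{He} S.~He, \emph{The branched deformations of the special Lagrangian submanifolds}, arXiv:2202.12282.

\bibitem{IJO} Y.~Imagi, D.~Joyce and J.~Oliveira dos Santos, \emph{Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\C^m$}, Duke Math. J. \textbf{165} (2016).

\bibitem{Joyce} D.~Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications}, J. Differential Geom. \textbf{63} (2003).

\bibitem{KM} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012).

\bibitem{Kap} N.~Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017).

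\bibitem{Lawlor} G.~Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989).

\bibitem{Lee1} Y.-I. Lee, \emph{Lagrangian minimal surfaces in K\"ahler--Einstein surfaces of negative scalar curvature}, Comm. Anal. Geom. \textbf{2} (1994).

\bibitem{Lee2} Y.-I. Lee, \emph{The deformation of Lagrangian minimal surfaces in K\"ahler--Einstein surfaces}, J. Differential Geom. \textbf{50} (1998).

\bibitem{LP} J.~D. Lotay and T.~Pacini, \emph{Complexified diffeomorphism groups, totally real submanifolds and K\"ahler--Einstein geometry}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem{LPpersist} J.~D. Lotay and T.~Pacini, \emph{From minimal Lagrangian to $J$-minimal submanifolds: persistence and uniqueness}, Boll. Unione Mat. Ital. \textbf{12} (2019).

\bibitem{LMN} B.~Lowe, F.~C. Marques and A.~Neves, \emph{Counting minimal Lagrangians via Mirzakhani functions}, arXiv:2605.04614.

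\bibitem{RS} L.~P. Rothschild and E.~M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. \textbf{137} (1976).

\bibitem{Ruan} W.-D. Ruan, \emph{H-minimal Lagrangian fibrations in K\"ahler manifolds and minimal Lagrangian vanishing tori in K\"ahler--Einstein manifolds}, arXiv:math/0309177.

\bibitem{Schoen} R.~Schoen, \emph{The role of harmonic mappings in rigidity and deformation problems}, Complex geometry (Osaka, 1990), Dekker, 1993.

\bibitem{SW} R.~Schoen and J.~Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. \textbf{58} (2001).

\bibitem{Smoczyk} K.~Smoczyk, \emph{A canonical way to deform a Lagrangian submanifold}, arXiv:dg-ga/9605005.

\bibitem{Sullivan} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976).

\end{thebibliography}

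\end{document}
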